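\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs,mathtools,enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{ques}[theo]{Question}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{nota}[theo]{Notation}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newtheorem{clai}[theo]{Claim}
\newtheorem*{rema*}{Remark}
\numberwithin{equation}{theo}
\setlist[enumerate]{label=(\thetheo.\arabic*), itemsep=.7ex}
\setlist[itemize]{leftmargin=*, itemsep=.7ex, label=$\circ$}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}
\newcommand{\sG}{\mathscr G}
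\newcommand{\sH}{\mathscr H}
\newcommand{\sI}{\mathscr I}
\newcommand{\sO}{\mathscr O}
\newcommand{\sQ}{\mathscr Q}
\newcommand{\sS}{\mathscr S}
\newcommand{\sT}{\mathscr T}
\newcommand{\sW}{\mathscr W}
\newcommand{\HH}{\mathrm H}
\newcommand{\lto}{\longrightarrow}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title[Reflexive sheaves without locally free resolutions]{Reflexive sheaves without locally free resolutions on compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a negative solution to the resolution problem for reflexive sheaves on compact K\"ahler manifolds.
On a modification of a complex torus, we construct a stable reflexive sheaf which is the kernel of a morphism of vector bundles, but is not a quotient of any vector bundle.
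The tangent sheaf of a foliation and a sheaf of logarithmic vector fields on the same manifold are not quotients of vector bundles either.

We also obtain simply connected examples in every dimension $\ge 15$.
This is in contrast with Voisin's counterexamples to the resolution property, on which all reflexive sheaves are locally free.
\end{abstract}

\maketitle

\section{Introduction}

Let $\sF$ be a coherent sheaf on a compact complex manifold $X$.
If $X$ is projective, then by Serre's theorem $\sF$ is a quotient of a vector bundle.
Passing to the kernel and repeating, one arrives at a finite locally free resolution of $\sF$.
Schuster showed that such resolutions still exist on non-algebraic surfaces~\cite{Sch82}.
In higher dimensions they do not: answering a question of Illusie, Voisin proved that the ideal sheaf of a point on a very general complex torus of dimension $\ge 3$ has none~\cite[Appendix]{Voi02}.
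For the corresponding problem on schemes and stacks, see~\cite{Tot04}.

Many of the sheaves one would like to resolve are \emph{reflexive}.
This is the case for tangent sheaves of foliations, for sheaves of logarithmic vector fields, and for the sheaves in the Kobayashi--Hitchin correspondence of Bando and Siu~\cite{BS94}.
Voisin's result says nothing about them.
Indeed, her argument shows that on the manifolds she considers, every reflexive sheaf is itself a vector bundle, see also Verbitsky~\cite{Ver04}.
The obstruction there lies entirely in the difference between a sheaf and its double dual.
This leaves the following problem open.

\begin{ques}[Resolution problem for reflexive sheaves] \label{question}
Is every reflexive sheaf on a compact K\"ahler manifold a quotient of a vector bundle?
\end{ques}

The kernel of a morphism of vector bundles is reflexive.
A positive answer would therefore provide a finite locally free resolution for every reflexive sheaf, and also for every cokernel of a morphism of vector bundles.
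The answer is positive on projective manifolds, on surfaces, and on the manifolds studied in~\cite{Voi02, Ver04}.
We are not aware of any earlier counterexample.
The aim of this paper is to show that the answer is negative, even for very natural sheaves.

\begin{theo}[Reflexive sheaves without resolutions, I] \label{main I}
There exist a compact K\"ahler manifold $X$ of dimension $15$, bimeromorphic to a complex torus, and prime divisors $E_1, \dots, E_6 \subset X$ such that none of the following reflexive sheaves is a quotient of a vector bundle.
\begin{enumerate}
\item \label{main.1} The sheaf of relations
\[ \sF \coloneqq \ker \Big( \bigoplus_{i=1}^6 \sO_X(-E_i) \xrightarrow{\ \mathrm{sum}\ } \sO_X \Big), \]
which is slope stable with respect to a suitable K\"ahler class.
\item \label{main.2} The sheaf $\sT_X(-\log E)$ of vector fields tangent to $E = E_1 + \dots + E_6$.
\item \label{main.3} The tangent sheaf of a certain holomorphic foliation of rank five on $X$.
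\end{enumerate}
In fact, none of them is a quotient of a coherent sheaf which is locally a third syzygy.
\end{theo}

\noindent
For the notion of syzygy used here, see Definition~\ref{syzygy}.

\begin{coro}[Reflexive sheaves without resolutions, II] \label{main II}
For every $d \ge 15$, there exists a simply connected compact K\"ahler manifold of dimension $d$ carrying a reflexive sheaf which is not a quotient of a vector bundle.
\end{coro}

\begin{rema*}
The manifold $X$ is easy to describe.
Let $A$ be a very general complex torus of dimension three, and let $Y$ be its blow-up at the origin.
Then $X$ is a resolution of the zero fibre of the addition map $Y^6 \to A$.
It is bimeromorphic to $A^5$, where all reflexive sheaves are locally free.
In particular, the answer to Question~\ref{question} for a given manifold is not a bimeromorphic invariant.
\end{rema*}

\begin{rema*}
Fibres of addition maps on products are a familiar source of failing finiteness properties in group theory, see Stallings~\cite{Sta63} and Dimca--Papadima--Suciu~\cite{DPS09}.
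Our example has the same shape, but the proof does not use their results.
\end{rema*}

\subsection*{Further problems}

We do not settle Question~\ref{question} in dimensions $3$ to $14$, and there is no reason to believe that $15$ is optimal.
One may also ask whether some local condition stronger than reflexivity, but weaker than local freeness, guarantees the existence of a resolution.

\begin{ques}[Higher syzygies]
Let $k \ge 1$.
Is there a compact K\"ahler manifold carrying a sheaf which is locally a $k$-th syzygy, but is not a quotient of a sheaf which is locally a $(k+1)$-st syzygy?
\end{ques}

Voisin's example is the case $k = 1$, and Theorem~\ref{main I} is the case $k = 2$.
Our construction gives no information for $k \ge 3$.

\subsection*{Outline of proof of Theorem~\ref{main I}}

At a suitable point $x \in X$, the six divisors $E_i$ meet in codimension three.
Their local equations $e_i$ therefore satisfy relations $\sum a_i e_i = 0$ whose coefficients do not all vanish at $x$.
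We show that no such relation lies in the image of a morphism $\sW \to \sF$ from a vector bundle.

The torus $A^5$ has no nonzero Hodge classes of degree two or four.
Consequently, away from the exceptional divisors, $\sW$ carries a canonical flat connection which is compatible with all morphisms (Proposition~\ref{reflexive standard}).
Each $E_i$ lies over a subtorus isomorphic to $A^4$, to which the same result applies.
From this we deduce that differentiating in the direction of that subtorus creates no pole along $E_i$.

The remaining poles form a Cousin datum near $x$, and this Cousin problem is solvable because the $E_i$ meet in codimension three.
Its solution allows us to differentiate relations coming from $\sW$ in directions \emph{normal} to $X$ in $Y^6$, although $\sW$ is defined only on $X$.
On $Y^6$, the six functions $e_i$ are independent coordinates.
Differentiating $\sum a_i e_i = 0$ thus gives $a_i(x) = 0$ for all $i$ (Proposition~\ref{key}).

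\section{Basic conventions and definitions}

Manifolds are connected and sheaves of $\sO$-modules are coherent.
A \emph{vector bundle} is a locally free sheaf of finite rank.
A \emph{resolution of singularities} always means the functorial one~\cite[Thms.~3.35,~3.45]{Kol07}.
It is an isomorphism over the smooth locus, and automorphisms lift to it.
For compact spaces it is a projective morphism, so the resolution of a compact K\"ahler space is a compact K\"ahler manifold.

We freely use the basic properties of reflexive sheaves on manifolds~\cite[Ch.~II, \S1.1]{OSS80}.
In particular, their sections extend across analytic subsets of codimension $\ge 2$, and a saturated subsheaf of a reflexive sheaf is reflexive.

\begin{defi}[Syzygies] \label{syzygy}
Let $X$ be a complex manifold, $x \in X$ and $R = \sO_{X,x}$.
An $R$-module $M$ is a \emph{$k$-th syzygy} if there is an exact sequence
\[ 0 \lto M \lto P_1 \lto \cdots \lto P_k \]
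with all $P_i$ free of finite rank.
A sheaf is \emph{locally a $k$-th syzygy} if all its stalks are $k$-th syzygies.
\end{defi}

For $k = 1$ this means torsion-free, and for $k = 2$ it means reflexive.
Vector bundles satisfy the condition for all $k$.

\begin{lemm}[A Cousin problem] \label{cousin}
Let $e_1, \dots, e_r \in R$ be nonzero elements generating an ideal $I$ of height three, and let $M$ be a third syzygy.
Suppose that elements $t_{jk} \in M[1/e_je_k]$ satisfy $t_{jk} + t_{kl} = t_{jl}$ for all $j, k, l$.
Then there exist $t_j \in M[1/e_j]$ with $t_{jk} = t_j - t_k$ for all $j, k$.
\end{lemm}

\begin{proof}
Since $M$ is torsion-free, all these localizations are submodules of $M[1/e_1 \cdots e_r]$.
The \v Cech complex on $e_1, \dots, e_r$ computes local cohomology~\cite[Thm.~7.13]{ILL07}, so the obstruction lies in $\HH^2_I(M)$.
As $R$ is regular, $\HH^q_I(R) = 0$ for $q \le 2$ by~\cite[Thm.~9.1]{ILL07}.
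In the notation of Definition~\ref{syzygy}, let $M_i$ be the image of $P_i \to P_{i+1}$.
The long exact sequences give $\HH^2_I(M) \cong \HH^1_I(M_1) \cong \HH^0_I(M_2)$, and the last group vanishes because $M_2 \subset P_3$.
\end{proof}

\section{Reflexive sheaves on powers of a very general torus}

This section contains the global input to the proof.
Up to Proposition~\ref{reflexive standard}, the material is known.
Local freeness of reflexive sheaves is due to Voisin~\cite[Appendix]{Voi02}, see also~\cite{Ver04}.
The flat connections go back to Matsushima and Morimoto~\cite{Mat59, Mor59}, and their functorial choice is an instance of Simpson's correspondence~\cite[\S3]{Sim92}.
We include the arguments because our tori are not simple, and because we need the precise form of the connection.

\subsection{Admissible tori}

\begin{defi}[Admissibility]
A complex torus $T$ is \emph{admissible} if $\HH^2(T, \Q)$ and $\HH^4(T, \Q)$ contain no nonzero Hodge classes.
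\end{defi}

An admissible torus has no subvarieties of codimension one or two.
In particular, all its meromorphic functions are constant.
Moreover, the first two rational Chern classes of every coherent sheaf on it vanish.

\begin{lemm}[Existence of admissible powers] \label{very general}
There is a three-dimensional complex torus $A$ such that $A^m$ is admissible for all $m \ge 1$.
\end{lemm}

\begin{proof}
Let $\mathcal J \subset \mathfrak{sl}_6(\R)$ be the $\mathrm{SL}_6(\R)$-conjugacy class of a complex structure on $\R^6$.
It is a connected real-analytic manifold.
Its linear span is a nonzero ideal, hence all of $\mathfrak{sl}_6(\R)$.
Each $J \in \mathcal J$ turns $A = \R^6/\Z^6$ into a complex torus, and a class $c \in \HH^{2p}(A^m, \Q)$ is a Hodge class for $J$ if and only if $J \cdot c = 0$ under the natural action of $\mathfrak{sl}_6(\R)$.

If $p \in \{1, 2\}$, the scalar matrix $\exp(2\pi \mathrm i/6) \in \mathrm{SL}_6(\C)$ acts on $\HH^{2p}(A^m, \C)$ by a scalar different from $1$.
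So no nonzero $c$ is annihilated by $\mathfrak{sl}_6(\R)$, and the equation $J \cdot c = 0$ defines a proper real-analytic subset of $\mathcal J$.
There are only countably many such classes, and Baire's theorem applies.
\end{proof}

\subsection{The canonical connection}

Let $T$ be any complex torus, with linear coordinates $z_a$ on its universal cover.

\begin{defi}[Standard bundles] \label{standard}
Let $(H, D)$ be a unitary flat bundle on $T$, and let $N = \sum N_a \, \mathrm d\bar z_a$, where the $N_a$ are commuting, nilpotent, $D$-parallel endomorphisms of $H$.
Then $\nabla \coloneqq D + N$ is a flat connection.
A holomorphic vector bundle isomorphic to some $(H, \nabla^{0,1})$ is called \emph{standard}.
We regard $\nabla$ as a flat holomorphic connection on it.
\end{defi}

Standard bundles, together with their connections, are preserved by direct sums, by $\mathscr Hom$, and by restriction to subtori.
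The trivial bundle is standard, with the trivial connection.

\begin{lemm}[Functoriality] \label{functorial}
Let $\sE$ and $\sE'$ be standard bundles on $T$.
\begin{enumerate}
\item \label{horizontal} Every morphism $\sE \to \sE'$ commutes with the connections.
In particular, $\nabla$ depends only on the holomorphic bundle.
\item \label{extension} Every extension of $\sE$ by $\sE'$ is standard.
\end{enumerate}
\end{lemm}

\begin{proof}
For any standard bundle, the $D$-parallel $H$-valued $(0, q)$-forms make up a subcomplex of the Dolbeault complex, with differential $N \wedge {-}$.
We claim that its inclusion is a quasi-isomorphism.
If $N = 0$, this holds because for a flat metric on $T$, the harmonic forms are exactly the parallel ones.
In general, $H$ has a filtration by $N_a$-invariant parallel subbundles such that $N$ vanishes on the graded pieces.
Taking parallel forms is an exact functor on unitary flat bundles, so the claim follows from the five lemma.

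Apply this to $\mathscr Hom(\sE, \sE')$.
For $q = 0$, we find that every morphism is $D$-parallel and intertwines $N$ and $N'$.
This gives~\ref{horizontal}.
For $q = 1$, we find that every extension class is represented by a parallel form $\beta$ with $N' \wedge \beta + \beta \wedge N = 0$.
The extension is then the standard bundle given by $H' \oplus H$ and $\left( \begin{smallmatrix} N' & \beta \\ 0 & N \end{smallmatrix} \right)$.
\end{proof}

We will use the following theorem of Bando and Siu~\cite{BS94}, cf.~\cite[Appendix]{Voi02}.
\emph{Let $\sS$ be a stable reflexive sheaf on a compact K\"ahler manifold $(Z, \omega)$ of dimension $n$.
If $\mathrm c_1(\sS) = 0$ and $\mathrm c_2(\sS) \cdot \omega^{n-2} = 0$ in real cohomology, then $\sS$ is a unitary flat vector bundle.}

\begin{prop}[Structure of reflexive sheaves] \label{reflexive standard}
Every reflexive sheaf $\sE$ on an admissible torus is a standard bundle.
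\end{prop}

\begin{proof}
We follow Voisin and argue by induction on the rank.
Let $\sS \subset \sE$ be a saturated subsheaf of minimal positive rank.
It is reflexive and has no subsheaves of smaller positive rank, so it is stable.
By admissibility and the theorem of Bando and Siu, $\sS$ is unitary flat, hence standard.

The quotient $\sQ = \sE/\sS$ is torsion-free, and $\sQ^{**}$ is standard by induction.
By admissibility, the support of $\sQ^{**}/\sQ$ has codimension $\ge 3$.
Thus $\Ext^q(\sQ^{**}/\sQ, \sS) = 0$ for $q \le 2$, and $\Ext^1(\sQ^{**}, \sS) \to \Ext^1(\sQ, \sS)$ is bijective.
It follows that $\sE$ embeds into an extension $\sE'$ of $\sQ^{**}$ by $\sS$, with cokernel $\sQ^{**}/\sQ$.
Since $\sE$ is reflexive, $\sE = \sE'$.
We conclude by~\ref{extension}.
\end{proof}

\subsection{Subsheaves along a subtorus}

The next lemma says that if a vector bundle is modified along an admissible subtorus, then the modification is generically constant in the direction of that subtorus.
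Elements of the Lie algebra of a torus are viewed as constant vector fields.

\begin{lemm}[Invariance of subsheaves] \label{invariance}
Let $T = S \times A$ be a product of complex tori with $T$ and $S$ admissible, and identify $S$ with $S \times \{0\}$.
Let $\sE$ be a vector bundle on $T$ and $\sG \subset \sE$ a coherent subsheaf.
Let $U \subset T$ be an open set such that $\sG = \sE$ on $U \setminus S$.
Then for all $t$ in a dense open subset of $U \cap S$, we have
\[ \nabla_\xi (\sG_t) \subset \sG_t \quad \text{for all } \xi \in \Lie S. \]
\end{lemm}

\begin{proof}
Let $\sI$ be the ideal sheaf of $S$ and $p \colon T \to S$ the projection.
The statement is local on $U$, so by the Nullstellensatz we may assume that $\sI^m \sE \subset \sG$ on $U$ for some $m$.
Consider the coherent sheaves
\[ \sG_m \coloneqq p_* \big( (\sG + \sI^m \sE)/\sI^m \sE \big) \ \subset \ \sE_m \coloneqq p_* \big( \sE/\sI^m \sE \big), \]
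which are defined on all of $S$.
The operators $\nabla_\xi$ for $\xi \in \Lie S$ preserve $\sI^m \sE$, hence they induce a connection on $\sE_m$.

Let $B \subset A$ be a small ball around $0$.
Over $S \times B$, the flat bundle $(\sE, \nabla)$ is the pullback of its restriction to $S$.
Therefore
\[ \sE_m \cong \sE|_S \otimes_\C \sO_{A,0}/\mathfrak m_0^m \]
as bundles with connection.
That is, the induced connection on $\sE_m$ is the canonical connection of a standard bundle on $S$.

The saturation of $\sG_m$ in $\sE_m$ is reflexive, hence standard by Proposition~\ref{reflexive standard} applied to $S$.
By~\ref{horizontal}, it is preserved by the connection.
It agrees with $\sG_m$ outside a proper analytic subset of $S$, and the assertion holds at every point of $U \cap S$ outside that subset.
\end{proof}

\section{Construction of the example}

In this section we define the manifold $X$ and the three sheaves of Theorem~\ref{main I}.
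The notation introduced here remains in force for the rest of the paper.

\subsection{The manifold}

\begin{nota} \label{setup}
Fix a torus $A$ as in Lemma~\ref{very general}, and put $V \coloneqq \Lie A \cong \C^3$.
Set
\[ T \coloneqq \big\{ (u_1, \dots, u_6) \in A^6 : u_1 + \dots + u_6 = 0 \big\}, \qquad T_i \coloneqq T \cap \{ u_i = 0 \}. \]
Let $Y \to A$ be the blow-up of the origin, and let $\sigma \colon Y^6 \to A^6 \to A$ be the addition map.
Put $X' \coloneqq \sigma^{-1}(0)$, let $X \to X'$ be the resolution of singularities, and denote by $f \colon X \to T$ the induced map.

The fibre of $X' \to T$ over the origin is $\PP(V)^6$, where $\PP(V)$ is the plane of lines in $V$.
We fix a point $x$ of this fibre corresponding to six lines, any three of which span~$V$.
\end{nota}

The tori $T \cong A^5$ and $T_i \cong A^4$ are admissible.
The homomorphism $u_i \colon T \to A$ splits, so $T \cong T_i \times A$.

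Near $x$ we regard the $u_i$ and $\sigma$ as $V$-valued functions on $Y^6$.
For each $i$, choose a linear form $\lambda_i \in V^*$ which is nonzero on the $i$-th line, and set $e_i \coloneqq \lambda_i(u_i)$ and $w_i \coloneqq u_i/e_i$.
Then $w_i$ takes values in the affine plane $\{ \lambda_i = 1 \}$, and the $e_i$ and $w_i$ together form a coordinate system on $Y^6$ near $x$.
In these coordinates,
\[ \sigma = e_1 w_1 + \dots + e_6 w_6. \]

\begin{lemm}[Geometry of $X$] \label{geometry}
The following statements hold.
\begin{enumerate}
\item \label{geom.1} $X$ is a compact K\"ahler manifold of dimension $15$, and $f$ is an isomorphism over $T \setminus \bigcup T_i$.
\item \label{geom.2} Over $T \setminus \bigcup_{j \ne i} T_j$, the map $f$ is the blow-up along $T_i$.
We denote by $E_i \subset X$ the closure of its exceptional divisor.
\item \label{geom.3} The map $\sigma$ is a submersion at $x$, so we may regard $x$ as a point of $X$.
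Any three of the $e_i$ are part of a coordinate system on $X$ at $x$, and $e_i$ is a local equation for $E_i$.
\end{enumerate}
\end{lemm}

\begin{proof}
Since $X'$ is locally defined by three equations in $Y^6$, all its components have dimension $\ge 15$.
The locus in $X'$ where exactly $s$ of the $u_i$ vanish has dimension $3(5 - s) + 2s = 15 - s$ if $s \le 4$.
It is empty if $s = 5$, and it has dimension $12$ if $s = 6$.
Hence $X'$ is irreducible and bimeromorphic to $T$.
Wherever some $u_i$ is nonzero, $\sigma$ is a submersion.
So $X'$ is smooth over $T \setminus \{0\}$, and it is reduced, being a local complete intersection.
As $Y^6$ is K\"ahler, \ref{geom.1} and~\ref{geom.2} follow.

At $x$ we have $\partial \sigma / \partial e_i = w_i(x)$, and any three of these vectors form a basis of $V$.
Thus $\sigma$ is a submersion at $x$.
Moreover, the equation $\sigma = 0$ expresses any three of the $e_i$ as linear combinations of the other three, with coefficients holomorphic in $w_1, \dots, w_6$.
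The other three and the $w_i$ are then coordinates on $X$.
In particular, $\{ e_i = 0 \} \subset X$ is a smooth hypersurface near $x$, at whose general point no other $e_j$ vanishes.
So it coincides with $E_i$ near $x$.
\end{proof}

\begin{nota}[Translation vector fields] \label{fields}
For $v \in V$, let $\partial_i^v$ be the meromorphic vector field on $Y^6$ induced by the constant vector field $v$ on the $i$-th factor of $A^6$.
Near $x$ we have $\partial_i^v e_i = \lambda_i(v)$ and $\partial_i^v w_i = (v - \lambda_i(v) w_i)/e_i$.
Hence
\begin{equation} \label{field rules}
e_i \partial_i^v \text{ is holomorphic}, \qquad \partial_i^v \sigma = v, \qquad \partial_i^v e_j = 0 \ \text{ for } j \ne i.
\end{equation}
\end{nota}

\subsection{The sheaves}

Let $\sF$ be the sheaf defined in~\ref{main.1}.
It is reflexive of rank five.

\begin{defi}[Value of a relation] \label{value}
An element of the stalk $\sF_x$ is a tuple $(e_1 a_1, \dots, e_6 a_6)$ with $a_i \in \sO_{X,x}$ and $\sum e_i a_i = 0$.
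Its \emph{value} is
\[ \ev(e_1 a_1, \dots, e_6 a_6) \coloneqq \big( a_1(x), \dots, a_6(x) \big) \in \C^6. \]
\end{defi}

The maps $u_i \colon X \to A$ have differentials $\mathrm du_i \colon \sT_X \to V \otimes \sO_X$, whose sum is zero.
Fix a nonzero vector $v_0 \in V$ and set
\[ \sT_{v_0} \coloneqq \big\{ \theta \in \sT_X : \mathrm du_i(\theta) \in \sO_X \cdot v_0 \text{ for all } i \big\}. \]
This is a saturated subsheaf of $\sT_X$.
It is the tangent sheaf of the pullback to $X$ of the linear foliation on $T$ with direction $\Lie T \cap (\C v_0)^6$, which has rank five.
This will be the foliation in~\ref{main.3}.

\begin{lemm}[Relations with nonzero value] \label{nonzero value}
Let $\sG$ be one of the sheaves $\sF$, $\sT_X(-\log E)$ and $\sT_{v_0}$.
Then there exist a morphism $\psi \colon \sG \to \sF$ and a germ $g \in \sG_x$ such that $\ev(\psi(g)) \ne 0$.
\end{lemm}

\begin{proof}
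Fix a nonzero linear form $\ell \in V^*$.
Since $\ell(\sigma)$ vanishes on $X$, the tuple
\[ \rho \coloneqq \big( e_1 \ell(w_1), \dots, e_6 \ell(w_6) \big) \]
lies in $\sF_x$.
Its value is nonzero because the $w_i(x)$ span $V$.
This settles the case $\sG = \sF$.
In the other two cases we find $\psi$ and $g$ with $\psi(g) = \rho$.

If a vector field $\theta$ is tangent to $E$, then $\mathrm du_i(\theta)$ vanishes on $E_i$, since $u_i$ is constant there.
So $\psi(\theta) \coloneqq \big( \ell(\mathrm du_i(\theta)) \big)_i$ defines a morphism $\sT_X(-\log E) \to \sF$.
The vector field $g = \sum e_i \, \partial/\partial e_i$ satisfies $g(\sigma) = \sigma$, so it is tangent to $X$.
It is also tangent to each $E_i$, and $\mathrm du_i(g) = e_i w_i$.
Thus $\psi(g) = \rho$.

For a local section $\theta$ of $\sT_{v_0}$, write $\mathrm du_i(\theta) = h_i v_0$.
At a general point of $E_i$, the image of $\mathrm du_i$ is the line in $V$ given by the projection $E_i \to \PP(V)$, and this line is not $\C v_0$.
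Hence $h_i$ vanishes on $E_i$, and $\psi(\theta) \coloneqq (h_i)_i$ defines a morphism $\sT_{v_0} \to \sF$.
By~\eqref{field rules}, the vector field $g = \sum \ell(w_i) \, e_i \partial_i^{v_0}$ is holomorphic and satisfies $g(\sigma) = \ell(\sigma) v_0$.
So it is tangent to $X$.
Since $\mathrm du_i(g) = e_i \ell(w_i) v_0$, it lies in $\sT_{v_0}$ and $\psi(g) = \rho$.
\end{proof}

\begin{lemm}[Stability] \label{stable}
The sheaf $\sF$ is slope stable with respect to some K\"ahler class on $X$.
\end{lemm}

\begin{proof}
Let $\omega_0$ be the pullback to $X$ of a K\"ahler class on $Y^6$ which is invariant under permutation of the factors.
The $E_i$ map bimeromorphically onto their images in $Y^6$, and these images are permuted transitively.
So the numbers $E_i \cdot \omega_0^{14}$ are positive and equal.
Adding a small K\"ahler class to $\omega_0$, we obtain a K\"ahler class $\omega$ for which the degrees $d_i \coloneqq E_i \cdot \omega^{14}$ satisfy $\frac65 \max d_i < \frac54 \min d_i$.

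Let $\sG \subset \sF$ be a saturated subsheaf of rank $k \ge 1$.
Since $\sF \subset \sO_X^{\oplus 6}$, it defines a meromorphic map from $X$ to the Grassmannian of $k$-planes in $\C^6$.
This map is constant because $T$ has no nonconstant meromorphic functions.
Thus
\[ \sG = (L \otimes \sO_X) \cap \bigoplus \sO_X(-E_i) \]
for some $k$-dimensional subspace $L$ of the hyperplane $\{ z_1 + \dots + z_6 = 0 \} \subset \C^6$.
Let $\Sigma$ be the set of those $i$ for which $z_i$ does not vanish identically on $L$.
Then $|\Sigma| \ge k + 1$, and looking at general points of the $E_i$ we find $\det \sG \cong \sO_X(-\sum_{i \in \Sigma} E_i)$.
For $k \le 4$ it follows that
\[ \mu_\omega(\sG) \le -\tfrac54 \min d_i < -\tfrac65 \max d_i \le \mu_\omega(\sF). \qedhere \]
\end{proof}

\section{Morphisms to the sheaf of relations}

The following proposition is the heart of the paper.
Its proof occupies this entire section.

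\begin{prop}[Vanishing of values] \label{key}
Let $\sW$ be a coherent sheaf on $X$ whose stalk $\sW_x$ is a third syzygy, and let $\phi \colon \sW \to \sF$ be any morphism.
Then $\ev(\phi(s)) = 0$ for all $s \in \sW_x$.
\end{prop}

Since $\sF$ is reflexive, $\phi$ factors through $\sW^{**}$, which has the same stalk at $x$ as $\sW$.
We may therefore assume that $\sW$ is reflexive.

\begin{nota} \label{key notation}
We write $R \coloneqq \sO_{X,x}$, $M \coloneqq \sW_x$ and $e \coloneqq e_1 \cdots e_6$.
The components of $\phi$ are denoted by $\phi_i \colon \sW \to \sO_X(-E_i) \subset \sO_X$, so that
\begin{equation} \label{phi rules}
\phi_i(M) \subset e_i R \qquad \text{and} \qquad \phi_1 + \dots + \phi_6 = 0.
\end{equation}
\end{nota}

By~\ref{geom.3}, the $e_i$ are pairwise non-associate prime elements of the factorial ring $R$.
They generate an ideal of height three, because $e_4, e_5, e_6$ lie in $(e_1, e_2, e_3)$.

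\subsection{The connection and its poles}

The sheaf $f_* \sW$ is torsion-free, and by Proposition~\ref{reflexive standard} its double dual $\sE \coloneqq (f_* \sW)^{**}$ is a standard bundle on $T$.
The natural maps
\[ \sW \longleftarrow f^* f_* \sW \lto f^* \sE \]
are isomorphisms over $T \setminus \bigcup T_i$.
Hence the canonical connection of $\sE$ induces a meromorphic connection $\nabla$ on $\sW$.
Near $x$, the preimage of $\bigcup T_i$ is $\{ e = 0 \}$.
So by the Nullstellensatz, the above maps give an isomorphism $M[1/e] \cong (f^* \sE)_x[1/e]$.

Every $\xi = (\xi_1, \dots, \xi_6) \in \Lie T \subset V^6$ lifts to the meromorphic vector field $\sum \partial_i^{\xi_i}$ on $X$, which we again call $\xi$.
It yields an operator $\nabla_\xi$ on $M[1/e]$, depending linearly on $\xi$.
Each $\phi_i$ induces a morphism $f_* \sW \to \sO_T$ and hence a morphism $\sE \to \sO_T$.
By~\ref{horizontal}, we get
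\begin{equation} \label{compatible}
\phi_i(\nabla_\xi s) = \xi \big( \phi_i(s) \big) \quad \text{for all } s \in M[1/e] \text{ and } \xi \in \Lie T.
\end{equation}

\begin{clai} \label{no pole}
For each $i$, there is a dense open subset of $E_i$ at whose points $y$ we have $\nabla_\xi(\sW_y) \subset \sW_y$ for all $\xi \in \Lie T_i$.
\end{clai}

\begin{proof}
Let $U$ be a small neighborhood in $T$ of an arbitrary point of $T_i \setminus \bigcup_{j \ne i} T_j$.
Over $U$, the map $f$ is the blow-up along $T_i$, so $\sO_X(-E_i)$ is relatively ample there.
By the relative version of Serre's theorem~\cite[Ch.~IV, Thm.~2.1]{BS76}, after shrinking $U$ there is an integer $m \ge 0$ such that $\sW(-mE_i)$ is generated over $f^{-1}(U)$ by
\[ \sG \coloneqq f_* \big( \sW(-mE_i) \big) \subset \sE. \]
The sheaf $\sG$ is coherent on all of $T$, and it equals $\sE$ on $U \setminus T_i$.
Lemma~\ref{invariance}, applied to $T \cong T_i \times A$, shows that $\nabla_\xi(\sG_t) \subset \sG_t$ for all $\xi \in \Lie T_i$ and all $t$ in a dense open subset of $U \cap T_i$.

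Let $y$ be a point over such a $t$.
Since $\xi$ is tangent to the centre of the blow-up, its lift is holomorphic at $y$ and preserves the ideal of $E_i$.
By the Leibniz rule, $\nabla_\xi$ preserves $\sO_{X,y} \cdot \sG_t = \sW(-mE_i)_y$, and then also $\sW_y$.
As $U$ varies, the points $y$ obtained in this way fill a dense open subset of $E_i$.
\end{proof}

\begin{clai} \label{two poles}
Let $\xi \in \Lie T$ satisfy $\xi_i = 0$ for all $i \notin \{ j, k \}$.
Then $\nabla_\xi(M) \subset M[1/e_j e_k]$.
\end{clai}

\begin{proof}
Let $s \in M$.
For large $m$, the element $s' \coloneqq (e_j e_k)^m \nabla_\xi s$ is represented by a section of $\sW(m \sum_{i \ne j,k} E_i)$ on a neighborhood of $x$.
The locus where $s'$ is not a section of $\sW$ is an analytic subset of $\bigcup_{i \ne j,k} E_i$.
For $i \ne j, k$ we have $\xi \in \Lie T_i$, so by Claim~\ref{no pole} this locus is nowhere dense in $E_i$.
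Hence it has codimension $\ge 2$.
Since $\sW$ is reflexive, it is empty.
\end{proof}

\subsection{Proof of Proposition~\ref{key}}

Let $s \in M$, and write $\phi_i(s) = e_i a_i$ with $a_i \in R$.
Fix an arbitrary vector $(c_1, \dots, c_6) \in \C^6$.
It suffices to show that $\sum c_i a_i(x) = 0$.

Consider the tangent vector $\eta_x \coloneqq \sum c_i \, \partial/\partial e_i$ of $Y^6$ at $x$, and put $v \coloneqq \mathrm d\sigma(\eta_x) \in V$.
Since $\sigma$ is a submersion at $x$, we can extend $\eta_x$ to a holomorphic vector field $\eta$ on a neighborhood of $x$ in $Y^6$ such that $\eta(\sigma)$ is identically equal to $v$.
By~\eqref{field rules}, the meromorphic vector field $\partial_j^v - \eta$ annihilates $\sigma$.
It therefore restricts to a derivation
\[ \delta_j \colon R \lto R[1/e_j]. \]
Again by~\eqref{field rules}, we have $\delta_j(e_i) = -\eta(e_i)|_X$ whenever $i \ne j$.

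The difference $\delta_j - \delta_k$ is the restriction of $\partial_j^v - \partial_k^v$.
In other words, for $j \ne k$ it is the vector $\xi_{jk} \in \Lie T$ with entry $v$ in position $j$, entry $-v$ in position $k$, and zeros elsewhere.
Put $\xi_{jj} \coloneqq 0$.
By Claim~\ref{two poles},
\[ t_{jk} \coloneqq \nabla_{\xi_{jk}} s \in M[1/e_j e_k]. \]
From $\xi_{jk} + \xi_{kl} = \xi_{jl}$ we get $t_{jk} + t_{kl} = t_{jl}$.
As $M$ is a third syzygy, Lemma~\ref{cousin} provides elements $t_j \in M[1/e_j]$ with $t_{jk} = t_j - t_k$.

\begin{clai} \label{normal derivative}
For each $i$, the element
\[ g_i \coloneqq \delta_j \big( \phi_i(s) \big) - \phi_i(t_j) \]
is independent of $j$ and lies in $R$.
Moreover $g_i(x) = -c_i a_i(x)$.
\end{clai}

\begin{proof}
The expressions for two indices $j$ and $k$ differ by $\xi_{jk} \big( \phi_i(s) \big) - \phi_i(\nabla_{\xi_{jk}} s)$, which is zero by~\eqref{compatible}.
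The expression for the index $j$ lies in $R[1/e_j]$.
Hence $g_i \in R[1/e_1] \cap R[1/e_2] = R$.

Now choose $j \ne i$.
We have
\[ \delta_j(e_i a_i) = -\eta(e_i) \, a_i + e_i \, \delta_j(a_i), \]
and $\phi_i(t_j) \in e_i R[1/e_j]$ by~\eqref{phi rules}.
Consequently
\[ g_i + \eta(e_i) \, a_i \in R \cap e_i R[1/e_j] = e_i R. \]
Evaluating at $x$, where $e_i = 0$ and $\eta(e_i) = c_i$, gives the last assertion.
\end{proof}

Finally, compute all six $g_i$ using one and the same index $j$.
Since $\sum \phi_i = 0$, we obtain $\sum g_i = 0$.
By Claim~\ref{normal derivative}, it follows that $\sum c_i a_i(x) = 0$. \qed

\begin{rema}
Proposition~\ref{key} is sharp.
After a change of basis, the map $R^6 \to R$ defining $\sF_x$ becomes $(e_1, e_2, e_3, 0, 0, 0)$.
So the fibre $\sF_x/\mathfrak m_x \sF_x$ has dimension six, and the kernel of $\ev$ on it is spanned by the three Koszul relations between $e_1, e_2, e_3$.
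These do come from vector bundles, namely from the obvious maps $\sO_X(-E_i - E_j) \to \sF$.
Thus the vector bundles on $X$ together generate exactly half of the fibre of $\sF$ at $x$.
\end{rema}

\section{Proof of main results}

\subsection{Proof of Theorem~\ref{main I}}

Take $X$ and $E_1, \dots, E_6$ as in Lemma~\ref{geometry}.
The stability of $\sF$ is Lemma~\ref{stable}.
Let $\sG$ be one of $\sF$, $\sT_X(-\log E)$ and $\sT_{v_0}$, and let $\psi \colon \sG \to \sF$ and $g \in \sG_x$ be as in Lemma~\ref{nonzero value}.
Suppose that there is a surjection $\alpha \colon \sW \to \sG$, where $\sW$ is locally a third syzygy, for instance a vector bundle.
Choose $s \in \sW_x$ with $\alpha(s) = g$.
Then $\ev \big( \psi(\alpha(s)) \big) \ne 0$, contradicting Proposition~\ref{key} for the morphism $\psi \circ \alpha$. \qed

\subsection{Proof of Corollary~\ref{main II}}

We transplant the example to a Kummer manifold.
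Call a sheaf $\sG$ on a compact complex space \emph{covered at} a point $y$ if there is a morphism $\sW \to \sG$ which is surjective at $y$, where $\sW$ is coherent and $\sW_y$ is free.
The above proof shows that $\sF$ is not covered at $x$.
If $\sG$ is covered at $y$, then the following sheaves are covered at the corresponding points:
\begin{itemize}
\item the pullback of $\sG$ under a holomorphic map,
\item the direct image of $\sG$ under a proper map which is an isomorphism over a neighborhood of the image of $y$,
\item the target of a morphism $\sG \to \sG'$ which is surjective at $y$,
\item the source of a morphism $\sG' \to \sG$ which is bijective at $y$.
\end{itemize}
For the last item, replace $\sW$ by the fibre product $\sW \times_\sG \sG'$.
The others are clear.

Choose $t_0 \in T \setminus \bigcup T_i$, and let $\iota$ be the involution $t \mapsto t_0 - t$ of $T$.
It induces a bimeromorphic involution of $X$.
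Let $\widehat X$ be the resolution of its graph in $X \times X$, and let $p \colon \widehat X \to X$ be the first projection.
Then $\widehat X$ is a compact K\"ahler manifold on which $\iota$ acts holomorphically, by exchanging the factors.
Since $f$ is an isomorphism over a neighborhood of $\iota(0) = t_0$, the map $p$ is an isomorphism over a neighborhood of $x$.
The point $\hat x = p^{-1}(x)$ is not fixed by $\iota$, because $t_0 \ne 0$.

The quotient $Q \coloneqq \widehat X/\langle \iota \rangle$ is a normal compact K\"ahler space~\cite[Ch.~IV, Cor.~1.2]{Var89}, and the quotient map $q \colon \widehat X \to Q$ is a local isomorphism at $\hat x$.
Let $\pi \colon K \to Q$ be the resolution.
It is an isomorphism over a neighborhood of $q(\hat x)$.
The compact K\"ahler manifold $K$ is bimeromorphic to $T/\langle \iota \rangle \cong T/\{\pm 1\}$, hence to the Kummer manifold of $T$, which is simply connected~\cite{Spa56}.
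The fundamental group is a bimeromorphic invariant of compact complex manifolds, so $K$ is simply connected.

Now set
\[ \sH \coloneqq q_* p^* \sF \qquad \text{and} \qquad \sG \coloneqq (\pi^* \sH)^{**}. \]
Suppose that the reflexive sheaf $\sG$ is a quotient of a vector bundle on $K$.
Then $\pi_* \sG$ is covered at $q(\hat x)$.
So is $\sH$, because $\sH \to \pi_* \sG$ is bijective there.
As $q$ is finite, the map $q^* \sH \to p^* \sF$ is surjective, and hence $p^* \sF$ is covered at $\hat x$.
It follows that $p_* p^* \sF$ and finally $\sF$ are covered at $x$, which is a contradiction.
This proves the case $d = 15$.

For $d > 15$, take the pullback of $\sG$ to $K \times \PP^{d-15}$, which is again reflexive.
A surjection onto it from a vector bundle would restrict on $K \times \{ \mathrm{pt} \}$ to a surjection from a vector bundle onto $\sG$. \qed

\end{document}
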